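\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mH}{\mathbb{H}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}
\title{Polynomial maps into spheres and sums of boundedly many squares on compact real varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Weierstrass approximation theorem for maps with values in a sphere. If $X$ is a compact real algebraic set of dimension $d\ge1$ and $m\ge 19^d$, every continuous map $X\to\mS^m$ is a uniform limit of polynomial maps $X\to\mS^m$. The bound does not depend on the degree, the singularities or the embedding of $X$. A map into a homogeneous space of a sufficiently large classical compact group can be approximated if and only if it is homotopic to a polynomial map. The proof deforms a constant map in a direction which is isotropic at infinity. The same deformation shows that every strictly positive polynomial on $X$ is a sum of at most $6\cdot38^d$ squares, without denominators. Finally, the coordinate ring of a smooth affine real surface with compact real locus has Pythagoras number at most $3732$.
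\end{abstract}

\section{Introduction}

A continuous map from a compact subset of $\mR^n$ to a vector space can be approximated by polynomial maps. If the values are required to lie on a sphere, the approximants have to solve the equation $p_0^2+\cdots+p_m^2=1$ exactly, and this equation can be very rigid. Wood showed in \cite{Wood} that every polynomial map $\mS^d\to\mS^m$ is constant when $m<2^k\le d$ for some $k$. Most work on polynomial maps into spheres concerns spheres and their products, see \cite{Baum, Loday, SelfMaps} and \cite[Chapter 13]{BCR}. The classical positive result on approximation is the density of the polynomial loops in a compact semisimple group, see \cite[Proposition 3.5.3]{PS}.

Much more is known once the problem is relaxed. For regular maps, in which denominators without real zeros are allowed, Bochnak and Kucharz proved in \cite{BK} that a map into a homogeneous space can be approximated as soon as it is homotopic to a regular map. For complex affine quadrics, every homotopy class of spheres has a polynomial representative, see \cite{ABH}. Both theories rely on rational curves or affine lines in the target. A real sphere contains no polynomial image of a line other than a point, so they do not apply to real polynomial maps.

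For a general compact real algebraic set $X$, the Positivstellensatz of Schm\"udgen (\cite{Schmudgen}) provides non-constant polynomial maps into some sphere, whose dimension depends on $X$. The problem we consider is whether one sphere works for all $X$ of a given dimension $d$. To our knowledge this was open even for the existence of a single non-constant map.

This is a problem about the length of sums of squares. Pfister proved in \cite{Pfister} that $2^d$ squares suffice in a function field of dimension $d$ over $\mR$. Mah\'e obtained bounds of the same kind for strictly positive regular functions in \cite{Mahe}. Without denominators the situation is different. Choi, Dai, Lam and Reznick showed in \cite{CDLR} that the lengths are unbounded in $\mR[x,y]$ and in every real affine algebra of dimension at least three. They asked whether this also holds for every real affine surface. For the growth of the length with the degree we refer to \cite{SchLength}.

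In this paper we show that polynomial maps $X\to\mS^m$ are dense in the continuous maps for every compact $X$ of dimension $d$, as soon as $m\ge19^d$. For homogeneous spaces of $SO(N)$, $SU(N)$ and $Sp(N)$ with $N>19^d$ we obtain the polynomial analogue of the theorem in \cite{BK}. The main step is a short representation of the constant $1$ as a sum of squares which survives small perturbations. As in the result of \cite{FOS} on generic complex forms, this comes down to the surjectivity of a differential. The difference is that we need surjectivity at a real point lying over one prescribed, very special, polynomial.

This step also bounds the number of squares in the theorems of Schm\"udgen, Putinar (\cite{Putinar}) and Reznick (\cite{Reznick}) by a function of the dimension alone. For smooth surfaces with compact real locus, Scheiderer proved in \cite{SchSurf} that every non-negative polynomial is a sum of squares. We bound the number of squares by an absolute constant, so the question in \cite{CDLR} has a negative answer for all these surfaces.

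We start by recalling what we need about sums of squares. Next we construct isotropic vectors at infinity and use them to deform the constant map. From this we derive the approximation theorems. We end with the applications to positive polynomials.

\section{Preliminaries}
\label{preliminaries}

By an affine algebra we mean a finitely generated commutative $\mR$-algebra $A$. Its real points are the $\mR$-algebra homomorphisms $A\to\mR$, with the Euclidean topology. For a real algebraic set $X\subset\mR^n$ we write $\mR[X]$ for the algebra of polynomial functions on $X$. Its set of real points is $X$ and its Krull dimension is $\dim X$, see \cite{BCR}.

For $b,c\in A^m$ we put $b\cdot c=\sum_ib_ic_i$ and $|b|^2=b\cdot b$.

\begin{definition}
The set of sums of $m$ squares in $A$ is denoted by $\Sigma_m$. The Pythagoras number of $A$ is the smallest $m\le\infty$ such that every sum of squares belongs to $\Sigma_m$.
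\end{definition}

Clearly $\Sigma_m+\Sigma_n\subset\Sigma_{m+n}$ and $\Sigma_m\Sigma_n\subset\Sigma_{mn}$. We will use three classical results.

\begin{itemize}
\item[(P)] (Pfister, \cite{Pfister}.) If $K$ is a field of transcendence degree at most $d$ over $\mR$ in which $-1$ is a sum of squares, then $-1$ is a sum of $2^d$ squares in $K$.
\item[(S)] (Schm\"udgen, \cite{Schmudgen}.) If the set of real points of an affine algebra is compact, every element which is strictly positive on this set is a sum of squares.
\item[(L)] (Markov and Luk\'acs, \cite[Theorem 1.21.1]{Szego}.) A real polynomial in $t$ which is non-negative on $[0,1]$ has the form $P_1^2+t(1-t)P_2^2$ if its degree is even, and the form $tP_1^2+(1-t)P_2^2$ if its degree is odd.
\end{itemize}

Our bounds are expressed by the numbers
\begin{eqnarray*}
s_d&=&2^{d+1}+d-1,\\
m_d&=&1+(s_{d-1}+1)\left[\binom{3d-1}{d-1}+\binom{4d-1}{d-1}\right],\\
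n_d&=&1+s_d^2+(2s_d+1)m_d,
\end{eqnarray*}
where $d\ge0$ in the first line and $d\ge1$ in the others. For instance $m_1=5$, $m_2=61$ and $n_2=1241$. The two binomial coefficients are at most $\frac13(27/4)^d$ and $\frac14(256/27)^d$. Together with $d-1\le2^{d-2}$ this gives
\begin{eqnarray*}
m_d\le19^d&\mbox{and}&n_d\le6\cdot38^d.
\end{eqnarray*}

The following lemma is due to Mah\'e, see \cite{Mahe}. We include the short proof.

\begin{lemma}
\label{level}
In an affine algebra $B$ of dimension at most $d$ without real points, $-1\in\Sigma_{s_d}$.
\end{lemma}
\begin{proof}
If $\sigma\in\Sigma_m$ and $1+\sigma$ is nilpotent, then $-\sigma$ is the square of a unit, so $-1\in\Sigma_m$. We can therefore assume that $B$ is reduced. For $d=0$ it is a product of copies of $\mC$, and $s_0=1$.

Now let $d\ge1$. By the Artin--Lang theorem, the total ring of fractions of $B$ is a finite product of fields in which $-1$ is a sum of squares. So (P) yields a non-zero-divisor $g$ with $-g^2=\tau\in\Sigma_{2^d}$. Induction, applied to $B/(g^2)$, gives $1+\sigma=g^2h$ with $\sigma\in\Sigma_{s_{d-1}}$ and $h\in B$. Hence
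\begin{eqnarray*}
-1&=&\sigma+\tau\left(\frac{h+1}{2}\right)^2+g^2\left(\frac{h-1}{2}\right)^2,
\end{eqnarray*}
which is a sum of $s_{d-1}+2^d+1=s_d$ squares.
\end{proof}

\section{Deformation of the constant map}
\label{deformation}

In this section $d\ge1$ and $A$ is an affine algebra of dimension at most $d$ whose set of real points is compact.

\subsection{Isotropic vectors at infinity}

Take generators $y_i$ of $A$. By (S), the element $C-\sum_iy_i^2$ is a sum of squares for a large constant $C$. We add the elements occurring in this sum to the generators and rescale. This gives generators $y_1,\cdots,y_n$ with
\begin{eqnarray}
\label{sphere}
y_1^2+\cdots+y_n^2&=&1.
\end{eqnarray}
There is no control on $n$, and $n$ will not enter the estimates.

\begin{definition}
The finite dimensional space $V_l\subset A$ is spanned by the monomials of degree at most $l$ in $y_1,\cdots,y_n$. The associated graded algebra is
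\begin{eqnarray*}
R=\bigoplus_{l\ge0}R_l&\mbox{with}&R_l=V_l/V_{l-1},\quad V_{-1}=0.
\end{eqnarray*}
\end{definition}

The algebra $R$ has the same dimension as $A$ and is generated by the classes $\overline{y}_i\in R_1$. Equation (\ref{sphere}) implies $\sum_i\overline{y}_i^2=0$, so every real point of $R$ vanishes on $R_1$. By graded Noether normalization there are $x_1,\cdots,x_d\in R_1$ and an integer $\gamma$ such that $R$ is generated, as a module over the subalgebra $\mR[x_1,\cdots,x_d]$, by homogeneous elements of degree at most $\gamma$.

\begin{lemma}
\label{negsquare}
For all sufficiently large $j$ and $1\le i\le d$, the element $-x_i^{2j}$ is a sum of $s_{d-1}$ squares of elements of $R_j$.
\end{lemma}
\begin{proof}
Let $B$ be the part of degree zero of $R[x_i^{-1}]$. Since $R[x_i^{-1}]=B[x_i,x_i^{-1}]$, the dimension of $B$ is at most $d-1$. Since $B\cong R/(x_i-1)$, it has no real points. Lemma \ref{level} expresses $-1$ as a sum of $s_{d-1}$ squares in $B$. Multiplication by $x_i^{2j}$, with $j$ large, turns this into an identity in $R$.
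\end{proof}

The next lemma provides isotropic vectors of high degree which generate a large ideal, and whose length depends only on $d$.

\begin{lemma}
\label{isotropic}
Let $r\ge1$. For all sufficiently large $j$ there is a vector $u$ with
\begin{eqnarray*}
(s_{d-1}+1)\binom{(r+1)d-1}{d-1}
\end{eqnarray*}
entries in $R_{rdj}$, such that $|u|^2=0$ and such that the ideal generated by the entries contains $R_l$ for all $l\ge(r+1)dj$.
\end{lemma}
\begin{proof}
Consider the monomials $\mu=x_1^{j\alpha_1}\cdots x_d^{j\alpha_d}$ with $\alpha_1+\cdots+\alpha_d=rd$. Their number is $\binom{(r+1)d-1}{d-1}$. Each $\mu$ is divisible by some $x_i^j$, so by lemma \ref{negsquare} the element $-\mu^2$ is a sum of the squares of $s_{d-1}$ elements of $R_{rdj}$. The entries of $u$ are all the $\mu$, each accompanied by these $s_{d-1}$ elements. Then $|u|^2=0$.

Assume $j\ge\gamma$ and $l\ge(r+1)dj$. The space $R_l$ is spanned by multiples of monomials $x_1^{\nu_1}\cdots x_d^{\nu_d}$ with $\sum_i\nu_i\ge l-\gamma\ge(rd+d-1)j$. For such a monomial
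\begin{eqnarray*}
\sum_{i=1}^d\left\lfloor\frac{\nu_i}{j}\right\rfloor&>&\frac1j\sum_{i=1}^d\nu_i-d\;\;\ge\;\;rd-1,
\end{eqnarray*}
so it is divisible by one of the $\mu$.
\end{proof}

\subsection{The deformation}

We look for sums of squares of the form
\begin{eqnarray}
\label{ansatz}
(1-\varepsilon\alpha)^2+\varepsilon|\beta|^2&=&1+\varepsilon\left(|\beta|^2-2\alpha+\varepsilon\alpha^2\right),
\end{eqnarray}
with $\alpha\in V_k$, $\beta\in V_k^m$ and $\varepsilon>0$ small. At $\varepsilon=0$ the bracket can only vanish if $|\beta|^2$, which a priori lies in $V_{2k}$, belongs to $V_k$. We first construct a non-degenerate solution of this undeformed problem.

\begin{lemma}
\label{undeformed}
Put $m=m_d-1$. There are arbitrarily large $k$ for which a vector $b\in V_k^m$ exists with
\begin{eqnarray*}
(i)& &|b|^2\in V_k,\\
(ii)& &b\cdot V_k^m+V_k=V_{2k}.
\end{eqnarray*}
\end{lemma}
\begin{proof}
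Take $j$ large and put $a=dj$ and $k=4a$. We apply lemma \ref{isotropic} twice. With $r=2$ and $2j$ in the place of $j$ we get a vector $u'$ of degree $4a$, whose entries generate $R_l$ for $l\ge6a$. With $r=3$ we get a vector $u''$ of degree $3a$, whose entries generate $R_l$ for $l\ge4a$. Their lengths add up to $m$.

We call $b=(b',b'')$ a lift if $b'$ has entries in $V_{4a}$ and represents $u'$, while $b''$ has entries in $V_{3a}$ and represents $u''$. Every lift has the following property, for any $h\in V_l$.
\begin{itemize}
\item If $6a\le l\le8a$, there is a vector $\delta$ with entries in $V_{l-4a}$ such that $h+2b'\cdot\delta\in V_{l-1}$.
\item If $4a<l<6a$, there is a vector $\delta$ with entries in $V_{l-3a}$ such that $h+2b''\cdot\delta\in V_{l-1}$.
\end{itemize}
In both cases the entries of $\delta$ lie in $V_k$. Descending from $l=8a$ to $l=4a+1$ proves $(ii)$ for every lift.

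Because $|u'|^2=|u''|^2=0$, every lift satisfies $|b|^2\in V_{8a-1}$. Suppose that a lift satisfies $|b|^2\in V_l$ with $4a<l<8a$, and choose $\delta$ as above for $h=|b|^2$.

If $l\ge6a$, we replace $b'$ by $b'+\delta$. The result is again a lift, since $l-4a<4a$. Its squared norm is $h+2b'\cdot\delta+|\delta|^2$, and this belongs to $V_{l-1}$ since $2(l-4a)<l$.

If $l<6a$, we replace $b''$ by $b''+\delta$. The same conclusions hold, since $l-3a<3a$ and $2(l-3a)<l$.

After finitely many steps we arrive at a lift which satisfies $(i)$.
\end{proof}

\begin{theorem}
\label{archimedean}
Let $A$ be an affine algebra of dimension at most $d$ with a compact set of real points, and let $g\in A$. Then $C+g\in\Sigma_{m_d}$ for all sufficiently large $C\in\mR$.
\end{theorem}
\begin{proof}
Choose $k$ and $b$ as in lemma \ref{undeformed}, with $g\in V_{2k}$. We consider the following polynomial map between finite dimensional real vector spaces,
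\begin{eqnarray*}
\Phi:\mR\times V_k\times V_k^m\to V_{2k},& &\Phi(\varepsilon,\alpha,\beta)=|\beta|^2-2\alpha+\varepsilon\alpha^2-\varepsilon g.
\end{eqnarray*}
By $(i)$ the point $(0,\frac12|b|^2,b)$ lies in its domain, and $\Phi$ vanishes there. The differential with respect to $(\alpha,\beta)$ at this point is
\begin{eqnarray*}
(\dot\alpha,\dot\beta)&\mapsto&2b\cdot\dot\beta-2\dot\alpha,
\end{eqnarray*}
which is surjective by $(ii)$. The implicit function theorem gives a solution $(\alpha,\beta)$ of $\Phi(\varepsilon,\alpha,\beta)=0$ for every sufficiently small $\varepsilon>0$. Equation (\ref{ansatz}) then reads
\begin{eqnarray*}
(1-\varepsilon\alpha)^2+|\sqrt{\varepsilon}\,\beta|^2&=&1+\varepsilon^2g.
\end{eqnarray*}
The left hand side is a sum of $m+1=m_d$ squares. Division by $\varepsilon^2$ proves the theorem, with $C=\varepsilon^{-2}$.
\end{proof}

\section{Approximation by polynomial maps}
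\label{approximation}

In this section $X$ is a compact real algebraic set of dimension at most $d$, with $d\ge1$. We use the $C^r$-topology, where $r=0$ in general and $r$ is any non-negative integer if $X$ is nonsingular. We let $G$ be one of the matrix groups $SO(N)$, $SU(N)$, $Sp(N)$ with $N>m_d$, and $\fg$ its Lie algebra. In each case $\fg$ is simple and $SO(N)\subset G$.

\subsection{Maps into compact groups}

The next lemma uses the argument which is applied to polynomial loops in \cite[Proposition 3.5.3]{PS}. Theorem \ref{archimedean} supplies the polynomial maps needed to start it.

\begin{lemma}
\label{exponentials}
For every $\xi\in C^r(X,\fg)$, the map $\exp\xi$ is a $C^r$-limit of polynomial maps $X\to G$.
\end{lemma}
\begin{proof}
The polynomial maps $X\to G$ form a group $\Gamma$, since inversion in $G$ is the conjugate transpose. Let $\overline\Gamma$ be its closure in the Banach algebra of matrix valued $C^r$-functions and put
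\begin{eqnarray*}
\fl&=&\{\xi\in C^r(X,\fg)\;|\;\exp(t\xi)\in\overline\Gamma\mbox{ for all }t\in\mR\}.
\end{eqnarray*}
The Trotter product formula and the commutator formula show that $\fl$ is a closed Lie algebra. It contains the constants $\fg$ and is invariant under conjugation by $\Gamma$.

The adjoint representation of a compact simple Lie algebra is absolutely irreducible. By Burnside's theorem, $\mathrm{ad}\,\fg$ generates the associative algebra $\mathrm{End}_{\mR}(\fg)$. So $\fl$ is invariant under all constant endomorphisms of $\fg$, which means that $\fl=\cA\otimes\fg$ for a closed subspace $\cA\subset C^r(X,\mR)$. This subspace contains $1$, and it is an algebra because $[\fg,\fg]=\fg$. We have to show that $\cA=C^r(X,\mR)$.

Let $g\in\mR[X]$. By theorem \ref{archimedean} we have $1-\eta^2g^2\in\Sigma_{m_d}$ for some $\eta>0$. Since $N>m_d$, there is a polynomial map $p:X\to\mS^{N-1}$ with first component $\eta g$. Let $\rho_p=1-2pp^T$ be the corresponding reflection and $e$ a constant unit vector. Then $\rho_p\rho_e\in\Gamma$, so
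\begin{eqnarray*}
\rho_pZ\rho_p\;\;=\;\;(\rho_p\rho_e)(\rho_eZ\rho_e)(\rho_p\rho_e)^{-1}&\in&\fl\qquad\mbox{for all }Z\in\mathfrak{so}(N).
\end{eqnarray*}
Hence $\cA$ contains the matrix entries of $\mathrm{Ad}(\rho_p)$ acting on $\mathfrak{so}(N)$. The adjoint representation of $O(N)$ has kernel $\pm1$ and $N\ge3$, so $\pm v\mapsto\mathrm{Ad}(\rho_v)$ is an injective immersion of real projective space.

For two distinct points $x,x'\in X$ we can choose $g$ with $g(x)=0\not=g(x')$. Then $p(x)\not=\pm p(x')$, so $\cA$ separates points. For $r=0$ the lemma now follows from the Stone--Weierstrass theorem.

If $X$ is nonsingular and $w$ is a non-zero tangent vector, we can choose $g$ with $dg(w)\not=0$. Then $dp(w)\not=0$, so $d\phi(w)\not=0$ for some $\phi\in\cA$. By Nachbin's theorem (\cite{Nachbin}), a unital subalgebra of $C^r(X,\mR)$ which separates points and has this property is dense.
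\end{proof}

\subsection{Maps into homogeneous spaces}

Let $Y$ be an orbit of $G$ in a finite dimensional real representation. Spheres, Stiefel manifolds, Grassmannians and $G$ itself are of this form. The matrix entries of such a representation are polynomial functions on $G$, so $\Gamma$ acts on the set of polynomial maps $X\to Y$.

\begin{lemma}
\label{factor}
If $F,P\in C^r(X,Y)$ are homotopic, there are $\xi_1,\cdots,\xi_l\in C^r(X,\fg)$ with
\begin{eqnarray*}
F&=&\exp(\xi_l)\cdots\exp(\xi_1)P.
\end{eqnarray*}
\end{lemma}
\begin{proof}
Let $\fg_y$ be the Lie algebra of the stabilizer of $y\in Y$. By the inverse function theorem, $(y,Z)\mapsto(y,\exp(Z)y)$, with $Z\in\fg_y^\perp$ small, is a diffeomorphism onto a neighborhood of the diagonal in $Y\times Y$. On this neighborhood we obtain a smooth function $Z(y,y')$ with $\exp(Z(y,y'))y=y'$.

We take a homotopy through $C^r$-maps and subdivide it into maps $P=F_0,F_1,\cdots,F_l=F$, such that each $(F_{i-1},F_i)$ takes values in this neighborhood. Then $\xi_i=Z(F_{i-1},F_i)$ has the required property.
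\end{proof}

\begin{theorem}
\label{oka}
Let $X$ be a compact real algebraic set of dimension at most $d$, and $Y$ an orbit of $SO(N)$, $SU(N)$ or $Sp(N)$ with $N>m_d$. A map $F\in C^r(X,Y)$ is a $C^r$-limit of polynomial maps $X\to Y$ if and only if it is homotopic to a polynomial map.
\end{theorem}
\begin{proof}
Maps into $Y$ which are sufficiently close are homotopic, so the condition is necessary. Conversely, let $F$ be homotopic to a polynomial map $P$. We factor $F$ as in lemma \ref{factor} and approximate each $\exp(\xi_i)$ by means of lemma \ref{exponentials}.
\end{proof}

We can now prove the Weierstrass theorem for spheres.

\begin{theorem}
\label{weierstrass}
Let $X$ be a compact real algebraic set of dimension at most $d$ and let $m\ge m_d$, for instance $m\ge19^d$. The polynomial maps $X\to\mS^m$ are dense in $C^0(X,\mS^m)$. If $X$ is nonsingular, they are dense in $C^\infty(X,\mS^m)$.
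\end{theorem}
\begin{proof}
The set $X$ has a triangulation of dimension at most $d<m$, so every map $X\to\mS^m$ is homotopic to a constant. We apply theorem \ref{oka} with $G=SO(m+1)$, for $r=0$ or for all $r$.
\end{proof}

\begin{remark}
The dimension of the sphere has to grow with $d$. By the theorem of Wood, a non-constant polynomial map $\mS^d\to\mS^m$ can only exist if $m>d/2$.
\end{remark}

\section{Positive polynomials}
\label{positive}

\subsection{Strictly positive polynomials}

Theorem \ref{archimedean} says that the cone of sums of squares is archimedean, with a bound on the length. The algebraic proof of (S) in \cite{BW} passes from the archimedean property to all strictly positive elements by an iteration, and each step increases the number of squares. We avoid this loss by collecting all steps in two polynomials of one variable, to which (L) applies.

\begin{theorem}
\label{strict}
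Let $A$ be an affine algebra of dimension at most $d$, with $d\ge1$, whose set $X$ of real points is compact. Every $f\in A$ which is strictly positive on $X$ is a sum of $n_d\le6\cdot38^d$ squares in $A$.
\end{theorem}
\begin{proof}
The algebra $A[z]/(z^2+f)$ has dimension at most $d$ and no real points. Lemma \ref{level} gives $-1=\sum_{i=1}^{s_d}(a_i+b_iz)^2$ with $a_i,b_i\in A$. Comparing the coefficients of $1$ in the basis $1,z$ yields
\begin{eqnarray}
\label{stengle}
f\tau&=&1+\sigma\qquad\mbox{with }\sigma,\tau\in\Sigma_{s_d}.
\end{eqnarray}
By theorem \ref{archimedean} there is a $C>0$ such that $C-\tau$ and $C+f$ belong to $\Sigma_{m_d}$. We put $t=\tau/C$, so $t\in\Sigma_{s_d}$ and $1-t\in\Sigma_{m_d}$.

For an even integer $l\ge C^2$ we define
\begin{eqnarray*}
S(t)=\sum_{i=0}^{l-1}(1-t)^i&\mbox{and}&T(t)=\frac1CS(t)-C(1-t)^l.
\end{eqnarray*}
From $1=(1-t)^l+tS(t)$ and equation (\ref{stengle}) we find
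\begin{eqnarray}
\label{threeterms}
f&=&(1-t)^l(C+f)+\frac{\sigma}{C}S(t)+T(t).
\end{eqnarray}
As polynomials in one variable, $S$ has odd degree and $T$ has even degree. On $[0,1]$ we have $S\ge l(1-t)^l$, so both are non-negative there. By (L),
\begin{eqnarray*}
S(t)\in\Sigma_{s_d+m_d}&\mbox{and}&T(t)\in\Sigma_{1+s_dm_d}.
\end{eqnarray*}
The first term in (\ref{threeterms}) lies in $\Sigma_{m_d}$, because $l$ is even. The total number of squares is $m_d+s_d(s_d+m_d)+1+s_dm_d=n_d$.
\end{proof}

\begin{remark}
Neither hypothesis can be dropped. For a real algebraic set of dimension at least three, the Pythagoras number of $\mR[X]$ is infinite by \cite{CDLR}, so strict positivity is needed. The Pythagoras number of $\mR[x,y]$ is infinite as well. In that ring the elements of $\Sigma_m$ of bounded degree form a closed set, so $f\notin\Sigma_m$ implies $f+\eta\notin\Sigma_m$ for small $\eta>0$. This shows that compactness is needed.
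\end{remark}

Theorem \ref{strict} bounds the number of squares in the Positivstellens\"atze of \cite{Schmudgen} and \cite{Putinar}, the latter in its version with a ball constraint.

\begin{corollary}
\label{psatz}
Let $K=\{x\in\mR^d\,|\,g_1(x)\ge0,\cdots,g_l(x)\ge0\}$, with polynomials $g_i$, be contained in the ball $|x|\le c$, and let $f$ be a polynomial which is strictly positive on $K$. Then there are representations
\begin{eqnarray*}
(i)& &f=\sum_{e\in\{0,1\}^l}\sigma_e\,g_1^{e_1}\cdots g_l^{e_l},\\
(ii)& &f=\sigma+\sigma'(c^2-|x|^2)+\sum_{i=1}^lh_i^2g_i,
\end{eqnarray*}
where the $h_i$ are polynomials and each of $\sigma_e,\sigma,\sigma'$ is a sum of $n_d$ squares of polynomials.
\end{corollary}
\begin{proof}
The algebra $\mR[x,z_1,\cdots,z_l]/(z_1^2-g_1,\cdots,z_l^2-g_l)$ is free over $\mR[x]$ with basis $z^e$, $e\in\{0,1\}^l$. It has dimension $d$ and a compact set of real points, on which $f>0$. Theorem \ref{strict} gives $f=\sum_{j=1}^{n_d}(\sum_ea_{j,e}z^e)^2$. The coefficient of $1$ in this identity is $(i)$, with $\sigma_e=\sum_ja_{j,e}^2$.

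Put $\phi_i=\max(-g_i,0)$. By compactness, the function $f-\sum_i(\lambda\phi_i)^2g_i=f+\lambda^2\sum_i\phi_i^3$ is strictly positive on the ball for large $\lambda$. This remains true if $\lambda\phi_i$ is replaced by a polynomial $h_i$ which is uniformly close to it. Applying $(i)$ to the ball and to $f-\sum_ih_i^2g_i$ proves $(ii)$.
\end{proof}

It also combines the uniform denominators of \cite{Reznick} with a bound of Pfister's type.

\begin{corollary}
\label{forms}
For every positive definite form $F$ in $d+1$ variables there is an integer $l\ge0$ such that $|x|^{2l}F$ is a sum of $n_d$ squares of forms.
\end{corollary}
\begin{proof}
Let $A$ be the part of degree zero of $\mR[x_0,\cdots,x_d][|x|^{-2}]$. This is an affine algebra of dimension $d$, and its real points form the real projective space. We apply theorem \ref{strict} to $F/|x|^{\deg F}$ and clear the denominators.
\end{proof}

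\subsection{Non-negative polynomials on surfaces}

In dimension two the polynomial is allowed to have zeros. We need a positive partition of unity, which is a version of a lemma in \cite{KMS}, see also \cite{SchSurf}.

\begin{lemma}
\label{partition}
Let $A$ be an affine algebra with a compact set $X$ of real points. If $u_1,\cdots,u_l\in A$ are non-negative on $X$ and generate the unit ideal, then $\sum_iw_iu_i=1$ for some $w_i\in A$ which are strictly positive on $X$.
\end{lemma}
\begin{proof}
Take $a_i\in A$ with $\sum_ia_iu_i=1$. The element $u=\sum_iu_i$ is strictly positive on $X$. For any $h\in A$ the elements $w_i=h+a_i(1-hu)$ satisfy $\sum_iw_iu_i=1$. They are strictly positive on $X$ if $h$ is uniformly close to $1/u$.
\end{proof}

The next proof also uses the extension of quadratic forms over a regular surface by reflexive lattices, as in \cite{CTS}.

\begin{theorem}
\label{surfaces}
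Let $A$ be the coordinate ring of a smooth irreducible affine surface over $\mR$ whose set $X$ of real points is compact. Every $f\in A$ which is non-negative on $X$ is a sum of $3732$ squares. In particular the Pythagoras number of $A$ is finite.
\end{theorem}
\begin{proof}
We can assume $f\not=0$. Let $H=A\otimes_{\mR}\mH$ be the algebra of quaternions over $A$, with its multiplicative norm $|q|^2$. For a prime ideal $\fp$ of height one we denote the valuation by $v_\fp$ and a uniformizer by $\pi$.

First we find $q_\fp\in H_\fp$ with $v_\fp(|q_\fp|^2)=v_\fp(f)$. If $v_\fp(f)$ is even we take $q_\fp=\pi^{v_\fp(f)/2}$, so $q_\fp=1$ for all but finitely many $\fp$. Suppose $v_\fp(f)$ is odd. The curve defined by $\fp$ then has only finitely many real points, since otherwise $f$ would change sign near a general one. By the Artin--Lang theorem and (P), $-1$ is a sum of two squares in its function field. Hence there is a quaternion $q=1+ai+bj\in H_\fp$ with $v_\fp(|q|^2)\ge1$. Because $|q+\pi|^2=|q|^2+2\pi+\pi^2$, one of $q$ and $q+\pi$ has a norm of valuation one. We let $q_\fp$ be its power with exponent $v_\fp(f)$.

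Now we consider the $A$-module
\begin{eqnarray*}
I&=&\bigcap_{\fp}q_\fp H_\fp\;\;\subset\;\;H.
\end{eqnarray*}
It is reflexive and satisfies $I_\fp=q_\fp H_\fp$, see \cite[Chapter VII, \S4]{Bourbaki}. Since $A$ is regular of dimension two, $I$ is locally free of rank four.

On each $I_\fp$ the quadratic form $Q(q)=|q|^2/f$ is isometric to a unit times the norm of $H_\fp$. As $A$ is normal, $Q$ maps $I$ into $A$, and its determinant in any local basis of $I$ is a unit. So $Q$ is non-degenerate modulo every maximal ideal. By the Chinese remainder theorem, for any finite set of closed points there is a $q\in I$ such that $Q(q)$ vanishes at none of them.

We choose $q_1\in I$ with $u_1=Q(q_1)\not=0$. Next we choose $q_2$ such that $u_2=Q(q_2)$ vanishes identically on no component of the curve $u_1=0$. Finally we choose $q_3$ such that $u_3=Q(q_3)$ vanishes at none of the finitely many common zeros of $u_1$ and $u_2$. Then $u_1,u_2,u_3$ generate the unit ideal. They are non-negative on $X$, because $fu_i=|q_i|^2$ and the set where $f>0$ is dense in $X$. Lemma \ref{partition} now gives
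\begin{eqnarray*}
f&=&w_1|q_1|^2+w_2|q_2|^2+w_3|q_3|^2,
\end{eqnarray*}
with $w_i$ strictly positive on $X$. By theorem \ref{strict} each $w_i$ is a sum of $n_2=1241$ squares, hence a sum of $311$ quaternion norms. The norm is multiplicative, so each term is a sum of $1244$ squares, and $f\in\Sigma_{3732}$.
\end{proof}

\section{Conclusion}

We asked whether polynomial approximation is possible for maps from a compact real algebraic set into a sphere whose dimension depends only on that of the set. The answer is positive for spheres of dimension at least $19^d$. For homogeneous spaces of sufficiently large classical groups, the only obstruction is the homotopy class.

These results follow from one construction. After a suitable embedding, a compact variety has no real points at infinity. It therefore carries short isotropic vectors there, and these determine a non-degenerate deformation of the constant map. The construction also removes the denominators from the bounds of Pfister and Mah\'e for strictly positive polynomials, at the price of a larger exponential. For smooth surfaces with compact real locus it leads to a finite Pythagoras number.

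We made no attempt to optimize the constants, and we do not determine the smallest sphere for which theorem \ref{weierstrass} holds in dimension $d$. Its dimension lies between $d/2$ and $19^d$. The method needs a target of large dimension, so it does not decide which homotopy classes of spheres have real polynomial representatives.

\end{document}
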